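\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title{On the Hausdorff Measure of the Free Boundary for Degenerate Bellman Obstacle Problems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that Caffarelli's Hausdorff measure estimate for the obstacle problem holds for Bellman operators with $C^{1,1}$ coefficients, with no ellipticity, hypoellipticity or divergence structure. If the forcing term is positive, the free boundary of every semiconvex viscosity solution has locally finite $(n-1)$-dimensional upper Minkowski content and is covered by countably many Lipschitz graphs. In particular, the coincidence set has locally finite perimeter. This applies to the optimal stopping of arbitrarily degenerate controlled diffusions. The proof shows that at each free boundary point the positivity set contains a cone whose axis changes only a bounded number of times as the scale varies.
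\end{abstract}

\section{Introduction}

Two classical theorems control the size of the free boundary in the obstacle problem with a positive forcing term. Br\'ezis and Kinderlehrer \cite{BK} proved that the coincidence set has locally finite perimeter. Caffarelli \cite{C} proved that the whole free boundary, singular points included, has locally finite $(n-1)$-dimensional Hausdorff measure. Both arguments differentiate the equation and integrate by parts. They extend to other operators in divergence form, such as the $p$-Laplacian \cite{LS}.

For convex fully nonlinear operators, the regularity of the solution and the regular part of the free boundary were studied by Lee \cite{Le} (see also \cite{FS}), and the singular part by Savin and Yu \cite{SY}. These works require uniform ellipticity.

Many obstacle problems are not elliptic in this sense. In the optimal stopping of a controlled diffusion, the diffusion matrices may have any rank. Plurisubharmonic envelopes \cite{BD} and their analogues in other geometries \cite{HL} also solve degenerate obstacle problems. Since the work of Krylov \cite{K} and Lions \cite{Li}, semiconvexity has been the standard regularity for degenerate Bellman equations. The free boundary, however, has been understood only under additional structure. There are results under thickness, monotonicity or cone assumptions for sub-Laplacians of step two \cite{DGP}, for Kolmogorov operators \cite{JKO,N}, and for certain stopping problems \cite{DS}. To our knowledge, it was not known for a general degenerate Bellman operator whether the free boundary has finite $\mathcal H^{n-1}$-measure, or even dimension at most $n-1$.

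We answer this question affirmatively in Theorem \ref{t5.1}. The estimate holds for every semiconvex solution and at every free boundary point, with a constant that depends only on the bounds for the data and for the solution.

In this generality there is no Harnack inequality, and the linearized operator has no useful relation with Lebesgue measure. We integrate along a diffusion attached to the solution instead. The main analytic step is a Caccioppoli inequality for the Taylor remainder, in which the integration by parts is performed in the increment variable. It gives quadratic growth at all small scales in one fixed direction.

Several ingredients are borrowed. The coupling of two diffusions driven by the same control and noise is standard in stochastic control \cite{K,Li}, and the regularization in Section 2 is that of Lasry and Lions \cite{LL}. Theorem \ref{t3.1} is in the spirit of the $W^{3,\varepsilon}$ estimates for uniformly elliptic equations \cite{CS,ASS}. The covering in Section 5 uses the regularized stopping distance of David and Semmes \cite{DaS}.

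Let $\Omega\subset\R^n$ be open, $n\geq2$. For $\alpha$ in an arbitrary index set, let
$$
F_\alpha u=\tfrac12\tr(\sigma_\alpha^TD^2u\,\sigma_\alpha)+b_\alpha\cdot\nabla u-c_\alpha u-f_\alpha,
\qquad Fu=\sup_\alpha F_\alpha u,
$$
where $\sigma_\alpha(x)$ is an $n\times m$ matrix. We consider continuous viscosity solutions of
$$
(P)\qquad u\geq0\ \text{ in }\Omega,\qquad Fu\leq0\ \text{ in }\Omega,\qquad Fu=0\ \text{ in }\{u>0\},
$$
and write $\Gamma=\Omega\cap\partial\{u>0\}$. We assume that, for some $M,\lambda>0$ and all $\alpha$,
\begin{gather}
\|\sigma_\alpha\|_{C^{1,1}}+\|b_\alpha\|_{C^{1,1}}+\|c_\alpha\|_{C^{1,1}}+\|f_\alpha\|_{C^{0,1}}\leq M,\qquad D^2f_\alpha\leq MI,\label{1.1}\\
f_\alpha\geq\lambda,\label{1.2}\\
u\leq M,\qquad D^2u\geq-MI.\label{1.3}
\end{gather}
The inequalities for Hessians are meant in the sense of distributions. Matrices carry the Hilbert--Schmidt norm, so no constant will depend on $m$. Since the results are local, we take $\Omega=B_8$, where $B_r=B_r(0)$.

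\begin{remark}
Nothing is assumed about the rank of $\sigma_\alpha$ or about commutators. First order operators are included. So are parabolic operators, when time is counted among the variables in \eqref{1.1}--\eqref{1.3}.
\end{remark}

\begin{remark}
Neither \eqref{1.2} nor \eqref{1.3} can simply be dropped. Every smooth $u\geq0$ solves $(P)$ for the Laplacian with $f=\Delta u$, and its zero set may be any closed set. For $Fu=u_{x_1x_1}-1$, the function $\frac12(x_1-g(x_2,\dots,x_n))_+^2$ solves $(P)$ for every continuous $g$, and $\Gamma$ is the graph of $g$. In Corollaries \ref{c5.1} and \ref{c5.2}, semiconvexity follows from the assumptions on the data.
\end{remark}

In Section 2 we regularize the problem and derive a differential inequality for the Taylor remainder. In Section 3 we find directions of quadratic growth, and in Section 4 we transfer them to the free boundary. Section 5 contains the measure estimate and two applications.

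\section{A class of regular solutions}

We say that $v\in\mathcal F(M,\lambda)$ if $v\in C^{1,1}(\R^n)$,
$$
0\leq v\leq1,\qquad|\nabla v|\leq\tfrac12,\qquad D^2v\geq-\tfrac12I,
$$
and there is a family of operators $F_q$, with smooth coefficients satisfying \eqref{1.1} in $B_6$, such that:
\begin{itemize}
\item[$i)$] for every $q$ we have $F_qv\leq0$ a.e. in $B_6$ and $f_q+c_qv\geq\lambda-Mv$ in $B_6$;
\item[$ii)$] $v$ is smooth in $B_6\cap\{v>0\}$, and for each $x$ in this set there is an index $q(x)$ with $F_{q(x)}v(x)=0$, such that the coefficients of $F_{q(x)}$ at $y$ are smooth functions of $(x,y)$.
\end{itemize}
No estimate will depend on an upper bound for $D^2v$.

\begin{proposition}\label{p2.1}
Let $u$ solve $(P)$ under \eqref{1.1}--\eqref{1.3}. There are $a,M',\lambda'>0$, depending only on $n,M,\lambda$, such that $au$ is a uniform limit in $B_6$ of functions in $\mathcal F(M',\lambda')$.
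\end{proposition}

\begin{proof}
Take smooth cutoff functions $0\leq\chi,\chi_1\leq1$. Let $\chi$ be supported in $B_7$ and equal to $1$ near $\overline B_6$, and let $\chi_1$ be supported in $B_{15/2}$ and equal to $1$ in $B_7$. By \eqref{1.3}, the function $\tilde u=\chi_1u$ is Lipschitz and semiconvex, with controlled constants. On the torus $\R^n/(16\mathbb Z)^n$ consider
$$
Gv=\chi^2Fv+c_0(\tilde u-v),
$$
where $c_0>M$ will be chosen large. This is a Bellman operator with coefficients $\chi\sigma_\alpha$, $\chi^2b_\alpha$, $c_0+\chi^2c_\alpha$ and $\chi^2f_\alpha-c_0\tilde u$. The function $\tilde u$ solves $\max\{Gv,-v\}=0$. By the comparison principle \cite[Section 3]{CIL} it is the only viscosity solution.

By the Arzel\`a--Ascoli theorem, the family of coefficients has a finite $1/j$-net in the uniform norm. Mollify its members, and append the columns of $j^{-1}I$ to each diffusion matrix. This gives smooth uniformly elliptic operators $G_1^j,\dots,G_{m_j}^j$. Choose $\varepsilon_j>0$ with $\varepsilon_j\log m_j\to0$, and put
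$$
G^jv=\varepsilon_j\log\sum_i\exp\big(G_i^jv/\varepsilon_j\big)=\max_q\sum_i\big(q_iG_i^jv-\varepsilon_jq_i\log q_i\big),
$$
where $q$ ranges over probability vectors. Then $G^j\to G$ locally uniformly in all the arguments. Moreover $G^j$ is a Bellman operator, with $\sigma_q=(\sqrt{q_i}\,\sigma_i^j)_i$, and it satisfies \eqref{1.1} uniformly in $j$.

By dynamic programming \cite{K,Li}, the solution of $\max\{G^jv,-v\}=0$ is
\begin{equation}\label{2.1}
v_j(x)=\sup_{(q_t),\,T}\ \E\int_0^T-f_{q_t}(X_t)\exp\Big(-\int_0^tc_{q_s}(X_s)\,ds\Big)dt,
\end{equation}
where $dX=\sigma_{q_t}(X)\,dW+b_{q_t}(X)\,dt$, $X_0=x$, and $T$ is a stopping time. For a fixed control and a unit vector $e$, It\^o's formula and Gronwall's lemma give
$$
\E|\partial_eX_t|^4+\E|\partial_e^2X_t|^2\leq Ce^{Ct},
$$
with $C=C(n,M)$ independent of $c_0$. Fix $c_0=c_0(n,M)$ large and differentiate under the integral, keeping the control and $T$ fixed. Each expectation in \eqref{2.1} is then bounded, Lipschitz and semiconvex in $x$, with constants depending only on $n$ and $M$. The same holds for their supremum $v_j$. By stability and uniqueness, $v_j\to\tilde u$ uniformly.

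Being a semiconvex supersolution of a smooth uniformly elliptic linear equation, $v_j$ is $C^{1,1}$. In $\{v_j>0\}$ it is smooth, by the Evans--Krylov theorem for Bellman equations \cite{Sa} and the Schauder estimates. There the maximizer $q_i(x)=\exp(G_i^jv_j(x)/\varepsilon_j)$ is smooth and positive, which gives $ii)$. Finally, in $B_6$ and for large $j$,
$$
f_q+c_qv_j\geq\lambda-Mv_j+c_0(v_j-u)-o(1)\geq\lambda/2-Mv_j.
$$
It remains to multiply $v_j$ and $f_q$ by a small constant $a$.
\end{proof}

We now fix $v\in\mathcal F(M,\lambda)$. The letters $c$ and $C$ denote positive constants depending only on $n,M,\lambda$. Let
$$
V(z)=\min_x\big\{v(x)+\tfrac12|z-x|^2\big\}.
$$
The minimizer $x(z)$ is the inverse of the bi-Lipschitz map $x\mapsto x+\nabla v(x)$, and it is $2$-Lipschitz. With $x=x(z)$ we have
\begin{equation}\label{2.2}
\nabla V(z)=\nabla v(x)=z-x,\qquad V(z)=v(x)+\tfrac12|\nabla v(x)|^2,
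\end{equation}
and $D^2V(z)=I-(I+D^2v(x))^{-1}$ a.e. Consequently
\begin{equation}\label{2.3}
0\leq V\leq v,\qquad|\nabla V|^2\leq2V,\qquad-I\leq D^2V\leq I.
\end{equation}
In particular $\sqrt V$ is $1$-Lipschitz. If $V(z)>0$, then $v(x(z))>0$ by \eqref{2.2}, so $V$ is smooth in $B_5\cap\{V>0\}$. Define
$$
\Phi(z,k)=V(z+k)-V(z)-\nabla V(z)\cdot k.
$$
By \eqref{2.3},
\begin{equation}\label{2.4}
|\Phi|\leq\tfrac12|k|^2,\qquad|\nabla_k\Phi|\leq|k|,\qquad\Phi(z,\cdot)\geq0\ \text{ if }V(z)=0.
\end{equation}
We work in the open set $\OO=\{z\in B_4:0<V(z)<r_*^2\}$, where we also put
$$
\rho(z,k)=\nabla_z\Phi(z,k)=\nabla V(z+k)-\nabla V(z)-D^2V(z)k.
$$
The small number $r_*=r_*(n,M,\lambda)\in(0,1)$ will be fixed in Section 4. The constants of Sections 2 and 3 do not depend on it.

\begin{lemma}\label{l2.1}
If $r_*$ is small, there are smooth fields $\sigma(z)$, $b(z)$ in $\OO$, and a continuous matrix field $N(z,k)$ in $\OO\times B_1$, with
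$$
|\sigma|+|b|\leq C,\qquad N(z,0)=0,\qquad|N(z,k)-N(z,k')|\leq C|k-k'|,
$$
such that the operator $L=\frac12\tr(\sigma^TD_z^2(\cdot)\,\sigma)+b\cdot\nabla_z$ satisfies
\begin{equation}\label{2.5}
\tr(\sigma^TD^2V\sigma)\geq c,\qquad LV\geq c\qquad\text{in }\OO,
\end{equation}
and, for every $z\in\OO$ and a.e. $k\in B_1$,
\begin{equation}\label{2.6}
L\Phi+\tr(N^TD_k\rho\,\sigma)\leq C|k|^2.
\end{equation}
\end{lemma}

\begin{proof}
Fix $z\in\OO$. Put $x_k=x(z+k)$, $Q_k=D^2v(x_k)$, $H_k=D^2V(z+k)$ and $q=q(x_0)$. Note that $x_k\in B_6$ and $D_k\rho=H_k-H_0$. Since $H_k=I-(I+Q_k)^{-1}$, for all vectors $\xi,\zeta$ we have
$$
H_k\zeta\cdot\zeta\leq Q_k\xi\cdot\xi+|\zeta-\xi|^2,
$$
with equality when $\zeta=(I+Q_k)\xi$. Let $P=Q_0\sigma_q(x_0)$, and apply this to the columns of $\sigma_q(x_k)$ and of $\zeta_k=\sigma_q(x_k)+P$. By $i)$, for a.e. $k$,
\begin{equation}\label{2.7}
\tfrac12\tr(\zeta_k^TH_k\zeta_k)\leq g(k)+\tfrac12|P|^2,\qquad g(k)=(f_q+c_qv-b_q\cdot\nabla v)(x_k).
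\end{equation}
By $ii)$, both sides are smooth near $k=0$ and equal at $k=0$. Hence their gradients agree there. Writing $[\psi]=\psi(k)-\psi(0)-\nabla\psi(0)\cdot k$, we obtain
\begin{equation}\label{2.8}
\big[\tfrac12\tr(\zeta_k^TH_k\zeta_k)\big]\leq[g].
\end{equation}

The functions $x_k$, $\nabla v(x_k)$ and $v(x_k)$ are $C$-Lipschitz in $k$, and \eqref{2.2} gives
$$
[x_k]=-\rho,\qquad[\nabla v(x_k)]=\rho,\qquad[v(x_k)]=-\nabla V(z)\cdot\rho+O(|k|^2).
$$
By \eqref{1.1} it follows that $[g]\leq\beta_1\cdot\rho+C|k|^2$, where $\beta_1=\beta_1(z)$ is smooth and $|\beta_1|\leq C$.

With $N_k=\sigma_q(x_k)-\sigma_q(x_0)$, the left side of \eqref{2.7} equals
$$
\tfrac12\tr(\zeta_0^TH_k\zeta_0)+\tr(N_k^TH_0\zeta_0)+\tr\big(N_k^T(H_k-H_0)\zeta_0\big)+\tfrac12\tr(N_k^TH_kN_k).
$$
For the first term we use $[H_k]=D_z^2\Phi$. The remainder of the second is $\beta_2\cdot\rho+O(|\zeta_0||k|^2)$, where $\beta_2=\beta_2(z)$ is smooth and $|\beta_2|\leq C|\zeta_0|$. The last two terms vanish to second order at $k=0$, so they equal their remainders. The last one is $O(|k|^2)$. Thus \eqref{2.8} becomes
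$$
\tfrac12\tr(\zeta_0^TD_z^2\Phi\,\zeta_0)+(\beta_2-\beta_1)\cdot\rho+\tr(N_k^TD_k\rho\,\zeta_0)\leq C(1+|\zeta_0|)|k|^2.
$$
Divide by $\gamma=1+|P|^2$. We get \eqref{2.6} with
$$
\sigma=\zeta_0/\sqrt\gamma,\qquad N=N_k/\sqrt\gamma,\qquad b=(\beta_2-\beta_1)/\gamma.
$$
By $i)$ and \eqref{2.2}, $g(0)\geq\lambda-Cr_*\geq\lambda/2$. Equality in \eqref{2.7} at $k=0$ therefore gives $\tr(\sigma^TH_0\sigma)\geq\min\{\lambda,1\}$. Since $|b\cdot\nabla V|\leq Cr_*$, \eqref{2.5} follows.
\end{proof}

\section{Quadratic growth along a diffusion}

For $z\in\OO$, let $Z$ solve
$$
dZ=\sigma(Z)\,dW+b(Z)\,dt,\qquad Z_0=z,
$$
up to its exit time $\tau$ from $\OO$. The coefficients are smooth and bounded, and $\E\tau\leq C$ by \eqref{2.5}. So $Z$ is a strong Markov process with a limit $Z_\tau\in\partial\OO$. It\^o's formula is always applied first up to the exit from a compact subset of $\OO$.

For a unit vector $e$, let $\mathcal C(e,\kappa)=\{k\neq0:|k/|k|-e|<\kappa\}$. Given $\kappa,\theta>0$ and unit vectors $e_1,\dots,e_J$, define
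\begin{gather*}
S_i(z,r)=\inf\big\{\Phi(z,k)/|k|^2:\ k\in\mathcal C(\pm e_i,\kappa),\ |k|\leq\theta r\big\},\\
A_i(r)=\{z\in\OO:S_i(z,r)\geq2\kappa\},\qquad A(r)=\bigcup_iA_i(r).
\end{gather*}
Here and below $\pm$ stands for the union over both signs. The function $S_i$ is nonincreasing in $r$ and upper semicontinuous in $z$, and $|S_i|\leq1/2$. Hence $A_i(r)$ is closed in $\OO$.

\begin{theorem}\label{t3.1}
There are $\kappa,\theta\in(0,1/8)$ and $e_1,\dots,e_J$, depending only on $n,M,\lambda$, with the following property. If $z\in B_3$ and $V(z)=r^2$ with $0<r\leq r_*/2$, then with probability at least $1/2$ the process $Z$ visits $A(r)$ before leaving $B_{r/2}(z)$.
\end{theorem}

We first prove two lemmas. The first says that $\Phi(Z,k)$ is almost a supermartingale. It will matter that the error is proportional to the probability of survival.

\begin{lemma}\label{l3.1}
Let $T\leq\tau$ be a stopping time with $V(Z_T)\leq r^2$, where $r\leq r_*$. Put $\pi=\PP(V(Z_T)>0)$. Then
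\begin{equation}\label{3.1}
\E|Z_T-z|^2\leq C\,\E T,\qquad\E T\leq Cr^2\pi,
\end{equation}
and, for $0<|k|\leq1/4$,
\begin{equation}\label{3.2}
\Phi(z,k)\geq\E\big[\Phi(Z_T,k)\,\mathbf 1_{\{V(Z_T)>0\}}\big]-Cr\pi|k|^2.
\end{equation}
\end{lemma}

\begin{proof}
Since $L|\cdot-z|^2\leq C$ and $LV\geq c$, \eqref{3.1} follows from It\^o's formula.

Let $dk_t=N(Z_t,k_t)\,dW_t$ with $k_0=k$. Let $T'$ be the minimum of $T$ and the first time at which $|k_t-k|=|k|$. Then
\begin{equation}\label{3.3}
\E|k_{T'}-k|^2\leq Cr^2\pi|k|^2,\qquad\PP(T'<T)\leq Cr^2\pi.
\end{equation}
By \eqref{2.6}, the drift of $\Phi(Z_t,k_t)$ before $T'$ is
$$
L\Phi+\tr(N^TD_k\rho\,\sigma)+\tfrac12\tr(N^TD_k^2\Phi\,N)\leq C|k|^2.
$$
To justify It\^o's formula, mollify $\Phi$ in $k$ at scale $\varepsilon$. The result is smooth in $(z,k)$. It satisfies the same inequality up to $O(\varepsilon)$, because $N$ is Lipschitz in $k$ and $D_k\rho$ is bounded. Letting $\varepsilon\to0$, we get
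$$
\Phi(z,k)\geq\E\,\Phi(Z_{T'},k_{T'})-Cr^2\pi|k|^2.
$$

We now use \eqref{2.4}. The event $\{T'<T\}$ contributes $O(r^2\pi|k|^2)$ to this expectation and to the one in \eqref{3.2}. On $\{T'=T,\ V(Z_T)=0\}$ the integrand is nonnegative. On $\{T'=T,\ V(Z_T)>0\}$ it is at least $\Phi(Z_T,k)-2|k||k_{T'}-k|$. This last event has probability at most $\pi$. By \eqref{3.3} and the Cauchy--Schwarz inequality, the expected error on it is at most $Cr\pi|k|^2$.
\end{proof}

The second lemma is the Caccioppoli inequality.

\begin{lemma}\label{l3.2}
For $0<t\leq1/4$,
$$
\E\int_0^\tau\int_{B_t}|\sigma(Z_s)^T\rho(Z_s,k)|^2\,dk\,ds\leq Ct^{n+4}.
$$
\end{lemma}

\begin{proof}
Let $\omega\in C_c^\infty(B_{2t})$ satisfy $0\leq\omega\leq1$, $\omega=1$ in $B_t$ and $|\nabla\omega|\leq C/t$. By \eqref{2.4}, the function $\psi=2t^2-\Phi$ takes values in $[0,4t^2]$ for $|k|\leq2t$. Put
$$
\mathcal E(z)=\int\omega(k)^2\psi(z,k)^2\,dk.
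$$
Then $0\leq\mathcal E\leq Ct^{n+4}$. Also $\mathcal E\in C^2(\OO)$, since translations of $D^2V$ are continuous in $L^1_{\rm loc}$. By \eqref{2.6},
$$
L\mathcal E\geq\int\omega^2|\sigma^T\rho|^2\,dk+2\sum_{i,l}\int\omega^2\psi N_{il}\,\partial_{k_i}(\sigma^T\rho)_l\,dk-Ct^{n+4}.
$$
We integrate the middle term by parts in $k$. As $|D_k(\omega^2\psi N)|\leq C\omega t^2$, Young's inequality gives
$$
L\mathcal E\geq\frac12\int\omega^2|\sigma^T\rho|^2\,dk-Ct^{n+4}.
$$
The lemma follows from It\^o's formula and $\E\tau\leq C$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t3.1}]
Let $y\in\OO$. The symmetric matrix $\sigma^TD^2V\sigma$ at $y$ has rank at most $n$ and trace at least $c$, so it has an eigenvalue at least $c/n$. Let $\xi$ be a corresponding unit eigenvector. By \eqref{2.3}, $|\sigma\xi|$ is bounded below, and it is also bounded above. Hence $e=\sigma\xi/|\sigma\xi|$ satisfies
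\begin{equation}\label{3.4}
D^2V(y)e\cdot e\geq10\kappa,\qquad|\rho(y,k)\cdot e|\leq C|\sigma(y)^T\rho(y,k)|,
\end{equation}
for some $\kappa=\kappa(n,M,\lambda)\in(0,1/10]$. Let $e_1,\dots,e_J$ be a $\kappa$-net of the unit sphere.

Put $t_j=2^{1-j}\theta r$ and
$$
\mathcal R(y)=\sum_{j\geq0}t_j^{-n-2}\int_{B_{t_j}}|\sigma(y)^T\rho(y,k)|^2\,dk.
$$
We claim that $\mathcal R(y)\leq\varepsilon$ implies $y\in A(r)$, for a small $\varepsilon$ independent of $\theta$. The function $|\sigma^T\rho|$ is $C$-Lipschitz in $k$ and vanishes at $k=0$. If it equals $h$ at a point with $t_j/4\leq|k|\leq t_j/2$, it is at least $h/2$ on a ball of radius $ch$ inside $B_{t_j}$. Thus $h^{n+2}\leq C\varepsilon t_j^{n+2}$, that is,
$$
|\sigma(y)^T\rho(y,k)|\leq C\varepsilon^{1/(n+2)}|k|\qquad\text{for }|k|\leq\theta r.
$$
On the other hand,
$$
\frac{d}{ds}\Big(\Phi(y,se)-\frac{s^2}{2}D^2V(y)e\cdot e\Big)=\rho(y,se)\cdot e.
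$$
For $\varepsilon$ small, \eqref{3.4} therefore gives $\Phi(y,se)\geq4\kappa s^2$ for $|s|\leq\theta r$. By \eqref{2.4}, the map $e'\mapsto\Phi(y,se')/s^2$ is $1$-Lipschitz on the unit sphere. So $S_i(y,r)\geq2\kappa$ if $|e_i-e|\leq\kappa$, and the claim is proved.

Since $\sqrt V$ is $1$-Lipschitz, $\overline{B_{r/2}(z)}\subset\OO$. Let $T$ be the exit time from this ball. Applying \eqref{3.1} to $\min\{T,c_1r^2\}$, we find $\PP(T\leq c_1r^2)\leq1/4$ for a small constant $c_1$. If $T>c_1r^2$ and $Z$ avoids $A(r)$ before $T$, then $\int_0^\tau\mathcal R(Z_s)\,ds\geq\varepsilon c_1r^2$. By Lemma \ref{l3.2}, this integral has expectation at most $C\theta^2r^2$. The probability of avoiding $A(r)$ is thus at most $1/4+C\theta^2/(\varepsilon c_1)$, which is less than $1/2$ for small $\theta$.
\end{proof}

\section{Cones at the free boundary}

We use the open truncated cones
$$
\mathcal T(\nu;s,t)=\{k\in\mathcal C(\nu,\kappa/4):s<|k|<t\},
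$$
which are empty when $s\geq t$.

\begin{theorem}\label{t4.1}
Let $u$ solve $(P)$ in $B_8$ under \eqref{1.1}--\eqref{1.3}. There are $\kappa>0$ and an integer $K\geq2$, depending only on $n,M,\lambda$, such that for each $x\in\Gamma\cap B_1$ there are radii $0\leq r_0\leq\dots\leq r_K=1$ and unit vectors $\nu_0,\dots,\nu_K$ with $u(x+k)>0$ for all $k$ in
\begin{equation}\label{4.1}
\mathcal T(\nu_0;0,r_0/K)\ \cup\ \bigcup_{j=1}^K\mathcal T(\pm\nu_j;Kr_{j-1},r_j/K).
\end{equation}
\end{theorem}

Only the innermost cone is one-sided. This will be essential in Section 5.

We return to $v\in\mathcal F(M,\lambda)$ and start $Z$ at a point $z\in B_2$ with $V(z)=\delta^2$, where $0<\delta\leq r_*/2$. Let $\mathcal D$ be the set of numbers $2^j\delta\leq r_*/2$, $j\geq0$, and let $R>r_*/4$ be the largest one. For $r\in\mathcal D$, let $T(r)$ be the minimum of $\tau$ and the first time at which $V(Z)=r^2$. Put
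$$
\pi(r)=\PP\big(V(Z_{T(r)})>0\big).
$$
This is positive, because $V(Z)$ is a submartingale. Let $E_r$ be the event that $V(Z)$ reaches $r^2$ before $Z$ leaves $B_3$. By \eqref{3.1}, the probability that $Z$ leaves $B_3$ by the time $T(r)$ is at most $C\,\E T(r)\leq Cr^2\pi(r)$. For small $r_*$ we thus have
\begin{equation}\label{4.2}
\pi(r)/2\leq\PP(E_r)\leq\pi(r).
\end{equation}
We now fix $r_*$ so that this holds and, in addition, $Cr_*\leq\kappa$ for the constant in \eqref{3.2}.

Let $\Lambda=4J/\kappa$, and let $r_0$ be the least $r\in\mathcal D$ such that $\pi(r)\leq\Lambda\pi(R)$. The next two lemmas treat the scales below and above $r_0$.

\begin{lemma}\label{l4.1}
There is a unit vector $\nu_0$ such that $V(z+k)\geq\delta^2/4$ for all $k\in\mathcal T(\nu_0;0,\theta r_0/2)$.
\end{lemma}

\begin{proof}
If $r_0=\delta$, any $\nu_0$ will do, since $\sqrt V$ is $1$-Lipschitz. Otherwise let $r=r_0/2$, so that $\pi(r)>\Lambda\pi(R)$. On $E_r$ we apply Theorem \ref{t3.1} at the time $T(r)$. In the ball of that theorem $\sqrt V\leq3r/2<R$. By \eqref{4.2}, there is therefore an index $i$ such that $Z$ visits $A_i(r)$ before $T(R)$ with probability
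$$
p\geq\frac{\pi(r)}{4J}\geq\frac{\pi(R)}{\kappa}.
$$
Let $T$ be the minimum of $T(R)$ and the hitting time of $A_i(r)$. Then $\PP(V(Z_T)>0)\leq p+\pi(R)$. For $k\in\mathcal C(\pm e_i,\kappa)$ with $|k|\leq\theta r$, \eqref{3.2} gives
$$
\frac{\Phi(z,k)}{|k|^2}\geq2\kappa p-\tfrac12\pi(R)-\kappa\big(p+\pi(R)\big)\geq\kappa p-\pi(R)\geq0.
$$

Write $\nabla V(z)=|\nabla V(z)|\,e$ with $|e|=1$, and choose the sign of $e_i$ so that $e_i\cdot e\geq0$. Let $\nu_0$ be the direction of $e_i+\kappa e/3$. Then $|\nu_0-e_i|\leq2\kappa/3$ and $\nu_0\cdot e\geq\kappa/4$. So $\mathcal C(\nu_0,\kappa/4)$ lies in $\mathcal C(e_i,\kappa)\cap\{k\cdot e\geq0\}$. For $k$ in this cone with $|k|\leq\theta r$ we get $V(z+k)\geq V(z)$.
\end{proof}

\begin{lemma}\label{l4.2}
There is $K=K(n,M,\lambda)$ with the following property. For some $l\leq K$ there are radii $r_0<\dots<r_l=R$ and unit vectors $\nu_1,\dots,\nu_l$ such that
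$$
V(z+k)\geq\delta^2/4\qquad\text{for }k\in\mathcal T(\pm\nu_j;Kr_{j-1},r_j/K),\quad1\leq j\leq l.
$$
\end{lemma}

\begin{proof}
Let $\PP'$ and $\E'$ denote probability and expectation conditioned on $E_{r_0}$. By \eqref{4.2}, \eqref{3.1} and the choice of $r_0$,
\begin{equation}\label{4.3}
\PP'(E_R)\geq\frac1{2\Lambda},\qquad\E'|Z_{T(r_0)}-z|^2\leq Cr_0^2.
\end{equation}

\emph{Step 1: the radii.} We define random radii in $\mathcal D$ by rounds. Given $r_j$, put $z_j=Z_{T(r_j)}$. Round $j$ takes place if $z_j\in B_3$, $V(z_j)=r_j^2$ and $r_j<R$. Otherwise the construction ends, and we set $l=j$.

In round $j$, let $y_j$ be the position of $Z$ at the first time, from $T(r_j)$ on, at which it lies in $A(r_j)$ or on $\partial B_{r_j/2}(z_j)$. Up to that time $\sqrt V\leq3r_j/2$.
\begin{itemize}
\item If $y_j\notin A(r_j)$, put $r_{j+1}=2r_j$.
\item If $y_j\in A(r_j)$, take the least $i=i_j$ with $S_i(y_j,r_j)\geq2\kappa$. Let $r_{j+1}$ be the least $r\in\mathcal D$ with $r>r_j$ and $S_i(y_j,r)\leq\kappa$. If there is none, put $r_{j+1}=R$.
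\end{itemize}
Thus $r_{j+1}$ is determined when $y_j$ is reached, which happens before $T(r_{j+1})$.

\emph{Step 2: the number of rounds.} Let $S=\sum_iS_i$ and
$$
U_j=S(z_j,r_j)\,\mathbf 1_{\{V(z_j)>0\}},
$$
so that $|U_j|\leq J/2$. Denote by $\mathcal G_j$ and $\mathcal G_j'$ the past of the process at the times defining $z_j$ and $y_j$. Suppose that round $j$ takes place. Apply \eqref{3.2} at $z_j$ and at $y_j$, take the infimum over $k$ in each double cone, and sum over $i$. This gives
\begin{align*}
U_j&\geq\E\big[S(y_j,r_j)\mid\mathcal G_j\big]-Cr_j,\\
S(y_j,r_{j+1})&\geq\E\big[U_{j+1}\mid\mathcal G_j'\big]-Cr_{j+1}.
\end{align*}
Since every $S_i$ is nonincreasing in $r$, the choice of $r_{j+1}$ gives
$$
S(y_j,r_j)-S(y_j,r_{j+1})\geq\kappa\big(\mathbf 1_{\{y_j\in A(r_j)\}}-\mathbf 1_{\{r_{j+1}=R\}}\big).
$$
Combining these three inequalities with Theorem \ref{t3.1}, we find on $\{l>j\}$
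$$
\kappa/2\leq\E\big[U_j-U_{j+1}+Cr_{j+1}+\kappa\mathbf 1_{\{r_{j+1}=R\}}\mid\mathcal G_j\big].
$$
Sum over $j$. The differences telescope, the radii add up to at most $2R$, and $r_{j+1}=R$ occurs at most once. Hence $\E'l\leq C$.

\emph{Step 3: the choice of a path.} By \eqref{3.1}, on $\{l>j\}$ we have
$$
\E\big[|z_{j+1}-y_j|^2\mid\mathcal G_j'\big]\leq Cr_{j+1}^2.
$$
Together with Step 2 and \eqref{4.3}, this yields
$$
\E'\Big[\,l+\frac{|z_0-z|^2}{r_0^2}+\sum_{j<l}\frac{|z_{j+1}-y_j|^2}{r_{j+1}^2}\Big]\leq C.
$$
As $\PP'(E_R)\geq1/(2\Lambda)$, there is a path in $E_R$ for which the quantity in brackets is at most $2\Lambda C$. Fix such a path. For it $r_l=R$ and $l\leq C$. Since $|y_j-z_j|\leq r_j/2$ and the radii at least double, we also have $|y_j-z|\leq Cr_j$ for all $j<l$.

\emph{Step 4: the cones.} If $r_{j+1}=2r_j$, the cone of index $j+1$ is empty for $K\geq2$. Otherwise $y_j\in A(r_j)$ and $S_{i_j}(y_j,r_{j+1}/2)\geq\kappa$. Put $\nu_{j+1}=e_{i_j}$. By \eqref{2.3}, $|\nabla V(y_j)|\leq3r_j$. Therefore
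$$
V(y_j+k)\geq V(y_j)-3r_j|k|+\kappa|k|^2\geq V(y_j)\geq\delta^2/4
$$
for $k\in\mathcal C(\pm\nu_{j+1},\kappa)$ with $3r_j/\kappa\leq|k|\leq\theta r_{j+1}/2$. Since $|y_j-z|\leq Cr_j$, for large $K$ the set of these points $y_j+k$ contains $z+\mathcal T(\pm\nu_{j+1};Kr_j,r_{j+1}/K)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t4.1}]
In Lemmas \ref{l4.1} and \ref{l4.2} we have $R>r_*/4$. After enlarging $K$, we may therefore replace $r_l$ by $1$ and put $r_j=1$ for $l<j\leq K$. Since $v\geq V$, we then have $v(z+k)\geq V(z)/4$ on a set of the form \eqref{4.1}.

Let $v_h\to au$ be given by Proposition \ref{p2.1}, with regularizations $V_h$, and use the constants of the class $\mathcal F(M',\lambda')$. Let $z$ be a point close to $x$ with $u(z)>0$. By uniform convergence,
$$
0<\liminf_hV_h(z)\leq\limsup_hV_h(z)\leq au(z)<r_*^2/4.
$$
So the preceding paragraph applies to $v_h$ at $z$ for large $h$. Along a subsequence the radii and the axes converge. The cones are defined by strict inequalities, so each point of the limit set \eqref{4.1} belongs to the approximating sets for large $h$. Hence $u(z+k)>0$ on the limit set.

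Now let $z\to x$ within $\{u>0\}$, along a sequence for which the radii and the axes again converge. If $k$ belongs to the limit set, then $k+x-z$ eventually belongs to the set attached to $z$. Thus $u(x+k)>0$.
\end{proof}

\section{$\mathcal H^{n-1}$-measure of the free boundary}

We can now prove our main result.

\begin{theorem}\label{t5.1}
Let $u$ solve $(P)$ in $B_8$ under \eqref{1.1}--\eqref{1.3}. There is $C=C(n,M,\lambda)$ such that, for $B_r(x_0)\subset B_1$ and $0<\delta\leq r$,
\begin{gather*}
\mathcal L^n\big(\{x:\operatorname{dist}(x,\Gamma\cap B_r(x_0))<\delta\}\big)\leq C\delta r^{n-1},\\
\mathcal H^{n-1}\big(\Gamma\cap B_r(x_0)\big)\leq Cr^{n-1}.
\end{gather*}
Moreover, $\Gamma\cap B_1$ is covered by countably many Lipschitz graphs, and $\{u=0\}$ has finite perimeter in $B_1$.
\end{theorem}

For each $x\in\Gamma\cap B_1$, fix radii $r_j(x)$ and axes $\nu_j(x)$ as in Theorem \ref{t4.1}. We divide $\Gamma\cap B_1$ into at most $C$ classes, in each of which $|\nu_j(x)-\nu_j|<\kappa/8$ for fixed unit vectors $\nu_0,\dots,\nu_K$. Let $\Pi_j$ be the orthogonal projection onto $\nu_j^\perp$. Since $u=0$ on $\Gamma$, there is $\mu=\mu(\kappa)\in(0,1)$ such that two points $x,y$ of the same class satisfy
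\begin{align}
|\Pi_0(x-y)|&\geq\mu|x-y|&&\text{if }|x-y|<\min\{r_0(x),r_0(y)\}/K,\label{5.1}\\
|\Pi_j(x-y)|&\geq\mu|x-y|&&\text{if }Kr_{j-1}(x)<|x-y|<r_j(x)/K,\quad j\geq1.\label{5.2}
\end{align}
In \eqref{5.1} we used the one-sided cones at both points. In \eqref{5.2} we used only the double cone at $x$.

\begin{lemma}\label{l5.1}
Let $0\leq j\leq K$ and $s,\delta>0$. Let $Y$ be a $\delta$-separated subset of one class, with $\operatorname{diam}Y\leq s$ and $r_j\geq s$ on $Y$. Then
$$
\#Y\leq C_j(1+s/\delta)^{n-1},\qquad C_j=C_j(n,\kappa,K).
$$
\end{lemma}

\begin{proof}
We may assume that $s\geq\delta$. After cutting $Y$ into a bounded number of pieces, we may also assume that $\operatorname{diam}Y<s/K$. For $j=0$, \eqref{5.1} shows that the projections of the points of $Y$ are $\mu\delta$-separated, and the bound follows.

Let $j\geq1$ and assume the lemma for $j-1$. For $x\in Y$ put
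$$
h(x)=\max\{Kr_{j-1}(x),\delta\},\qquad d(x)=\min\Big\{s,\ \min_{y\in Y}\big(h(y)+|x-y|\big)\Big\}.
$$
Then $d$ is $1$-Lipschitz and $\delta\leq d\leq\min\{h,s\}$. We claim that
\begin{equation}\label{5.3}
\mu|x-x'|\leq|\Pi_j(x-x')|+2d(x)\qquad\text{for }x,x'\in Y.
\end{equation}
This is clear if $d(x)=s$. Otherwise $d(x)=h(y)+|x-y|$ for some $y\in Y$. By \eqref{5.2}, $\mu|x'-y|\leq|\Pi_j(x'-y)|+h(y)$, and \eqref{5.3} follows from the triangle inequality.

By Vitali's lemma there are points $x_i\in Y$, with $d_i=d(x_i)$, such that the balls $B_{d_i/10}(x_i)$ are disjoint and the balls $B_{d_i/2}(x_i)$ cover $Y$. Let $D_i\subset\nu_j^\perp$ be the disc of center $\Pi_jx_i$ and radius $\mu d_i/4$. If $D_i$ meets $D_l$ and $d_l\leq d_i$, then \eqref{5.3} gives
$$
d_i-d_l\leq|x_i-x_l|\leq d_i/2+2d_l/\mu.
$$
Hence $d_i\leq6d_l/\mu$ and $|x_i-x_l|\leq5d_l/\mu$. As the balls $B_{d_i/10}(x_i)$ are disjoint, each disc meets at most $C$ others. All the discs lie in one disc of radius $2s$, so
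\begin{equation}\label{5.4}
\sum_id_i^{n-1}\leq Cs^{n-1}.
\end{equation}

It remains to show that $Y_i=Y\cap B_{d_i/2}(x_i)$ has at most $C(d_i/\delta)^{n-1}$ points. This is clear if $d_i\leq2\delta$. Otherwise $h\geq d\geq d_i/2>\delta$ on $Y_i$, and so $r_{j-1}\geq d_i/(2K)$ there. We cut $Y_i$ into a bounded number of pieces of diameter at most $d_i/(2K)$, and apply the induction hypothesis to each of them. Summing over $i$ and using \eqref{5.4} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t5.1}]
Let $X$ be a maximal $\delta$-separated subset of $\Gamma\cap B_r(x_0)$. Divide it into at most $C$ sets of diameter at most $r$, each contained in one class. Since $r_K=1\geq r$, Lemma \ref{l5.1} with $j=K$ gives $\#X\leq C(r/\delta)^{n-1}$. The balls of radius $2\delta$ centered in $X$ cover the $\delta$-neighborhood of $\Gamma\cap B_r(x_0)$. Both estimates follow. A set whose boundary has finite $\mathcal H^{n-1}$-measure has finite perimeter \cite[Proposition 3.62]{AFP}.

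Finally, for $x\in\Gamma\cap B_1$ let $j(x)$ be the least index with $r_j(x)>0$. For given $j$ and $i\in\mathbb N$, consider the points of one class with $j(x)=j$ and $r_j(x)\geq1/i$. By \eqref{5.1} or \eqref{5.2}, each set of such points with diameter less than $1/(iK)$ lies in a Lipschitz graph over $\nu_j^\perp$. Countably many of these sets cover $\Gamma\cap B_1$.
\end{proof}

We close with two problems in which semiconvexity comes from the data. In the first, $X$ is the diffusion with coefficients $\sigma_{\alpha_t}$, $b_{\alpha_t}$ started at $x$. The control $\alpha_t$ takes values in a compact metric space, on which the coefficients depend continuously.

\begin{corollary}\label{c5.1}
Assume \eqref{1.1} in $\R^n$ and $c_\alpha\geq c_0$, where $c_0=c_0(n,M)$ is large. Let $g$ be bounded together with its derivatives up to order four, and let
$$
w(x)=\sup_{(\alpha_t),\,T}\E\Big[e^{-I_T}g(X_T)-\int_0^Te^{-I_t}f_{\alpha_t}(X_t)\,dt\Big],\qquad I_t=\int_0^tc_{\alpha_s}(X_s)\,ds.
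$$
Then, in the open set $\{Fg<0\}$, the boundary of the stopping region $\{w=g\}$ is countably $(n-1)$-rectifiable and has locally finite $\mathcal H^{n-1}$-measure.
\end{corollary}

\begin{proof}
By It\^o's formula, $u=w-g$ has the form \eqref{2.1}, with running cost $-F_\alpha g$. As in the proof of Proposition \ref{p2.1}, it is bounded and semiconvex, and it solves $(P)$ with $-F_\alpha g$ in place of $f_\alpha$. Condition \eqref{1.2} holds near every point where $Fg<0$. We apply Theorem \ref{t5.1} after a dilation.
\end{proof}

For the second, let $\mathbb G$ be a nonempty closed set of $p$-dimensional subspaces of $\R^n$. Following Harvey and Lawson \cite{HL}, an upper semicontinuous function $w$ is $\mathbb G$-plurisubharmonic if $\tr(D^2w|_E)\geq0$ in the viscosity sense for all $E\in\mathbb G$. These functions form a convex cone. Examples of $\mathbb G$ are all $p$-planes, complex lines, Lagrangian planes, and the planes of a constant calibration.

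\begin{corollary}\label{c5.2}
Let $\varphi\in C^4(\R^n)$ be bounded below, with $D^2\varphi\leq MI$, and let $w$ be its largest $\mathbb G$-plurisubharmonic minorant. Then, in the open set where $\min_{E\in\mathbb G}\tr(D^2\varphi|_E)>0$, the boundary of $\{w=\varphi\}$ is countably $(n-1)$-rectifiable and has locally finite $\mathcal H^{n-1}$-measure.
\end{corollary}

\begin{proof}
For each $k$, the function $\frac12\big(w(\cdot+k)+w(\cdot-k)\big)-\frac M2|k|^2$ is a $\mathbb G$-plurisubharmonic minorant of $\varphi$, so it lies below $w$. Since $w$ is locally bounded, it is semiconcave. Thus $u=\varphi-w$ is locally semiconvex. By Perron's method, $u$ solves $(P)$ with $F_Eu=\tr(D^2u|_E)-\tr(D^2\varphi|_E)$, and Theorem \ref{t5.1} applies after a dilation.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AFP} L. Ambrosio, N. Fusco and D. Pallara, \emph{Functions of Bounded Variation and Free Discontinuity Problems}, Oxford University Press, 2000.

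\bibitem{ASS} S. Armstrong, L. Silvestre and C. Smart, Partial regularity of solutions of fully nonlinear, uniformly elliptic equations, \emph{Comm. Pure Appl. Math.} 65 (2012).

\bibitem{BD} R. Berman and J.-P. Demailly, Regularity of plurisubharmonic upper envelopes in big cohomology classes, arXiv:0905.1246.

\bibitem{BK} H. Br\'ezis and D. Kinderlehrer, The smoothness of solutions to nonlinear variational inequalities, \emph{Indiana Univ. Math. J.} 23 (1974).

\bibitem{C} L. A. Caffarelli, A remark on the Hausdorff measure of a free boundary, and the convergence of coincidence sets, \emph{Boll. Un. Mat. Ital. A} 18 (1981).

\bibitem{CS} L. A. Caffarelli and P. E. Souganidis, A rate of convergence for monotone finite difference approximations to fully nonlinear, uniformly elliptic PDEs, \emph{Comm. Pure Appl. Math.} 61 (2008).

\bibitem{CIL} M. G. Crandall, H. Ishii and P.-L. Lions, User's guide to viscosity solutions of second order partial differential equations, \emph{Bull. Amer. Math. Soc.} 27 (1992).

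\bibitem{DGP} D. Danielli, N. Garofalo and A. Petrosyan, The sub-elliptic obstacle problem: $C^{1,\alpha}$ regularity of the free boundary in Carnot groups of step two, \emph{Adv. Math.} 211 (2007).

\bibitem{DaS} G. David and S. Semmes, Singular integrals and rectifiable sets in $\R^n$, \emph{Ast\'erisque} 193 (1991).

\bibitem{DS} T. De Angelis and G. Stabile, On Lipschitz continuous optimal stopping boundaries, \emph{SIAM J. Control Optim.} 57 (2019).

\bibitem{FS} A. Figalli and H. Shahgholian, A general class of free boundary problems for fully nonlinear elliptic equations, \emph{Arch. Ration. Mech. Anal.} 213 (2014).

\bibitem{HL} F. R. Harvey and H. B. Lawson, Geometric plurisubharmonicity and convexity: an introduction, \emph{Adv. Math.} 230 (2012).

\bibitem{JKO} J. Jeon, T. Kim and J. Oh, Kolmogorov obstacle problems: Euclidean free boundary regularity under a cone condition, arXiv:2611.09428.

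\bibitem{K} N. V. Krylov, \emph{Controlled Diffusion Processes}, Springer, 1980.

\bibitem{LL} J.-M. Lasry and P.-L. Lions, A remark on regularization in Hilbert spaces, \emph{Israel J. Math.} 55 (1986).

\bibitem{Le} K.-A. Lee, \emph{Obstacle Problems for the Fully Nonlinear Elliptic Operators}, Ph.D. thesis, New York University, 1998.

\bibitem{LS} K.-A. Lee and H. Shahgholian, Hausdorff measure and stability for the $p$-obstacle problem $(2<p<\infty)$, \emph{J. Differential Equations} 195 (2003).

\bibitem{Li} P.-L. Lions, Optimal control of diffusion processes and Hamilton--Jacobi--Bellman equations, I and II, \emph{Comm. Partial Differential Equations} 8 (1983).

\bibitem{N} K. Nystr\"om, Higher regularity of regular free boundaries for the Kolmogorov obstacle problem, arXiv:2609.29676.

\bibitem{Sa} M. V. Safonov, On the classical solution of nonlinear elliptic equations of second order, \emph{Math. USSR-Izv.} 33 (1989).

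\bibitem{SY} O. Savin and H. Yu, Regularity of the singular set in the fully nonlinear obstacle problem, \emph{J. Eur. Math. Soc.} 25 (2023).

\end{thebibliography}

\end{document}
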